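\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\dv}{{\rm div}\,}
\def \fg{{\mathfrak g}}
\def \fh{{\mathfrak h}}
\def \fk{{\mathfrak k}}
\def \fp{{\mathfrak p}}
\def \fq{{\mathfrak q}}
\def \fa{{\mathfrak a}}
\def \fb{{\mathfrak b}}
\def \fm{{\mathfrak m}}
\def \fn{{\mathfrak n}}
\def \fr{{\mathfrak r}}
\def \fs{{\mathfrak s}}
\def \ft{{\mathfrak t}}
\def \fu{{\mathfrak u}}
\def \R{{\mathbb R}}
\def \C{{\mathbb C}}
\def \cA{{\mathcal A}}
\def \cC{{\mathcal C}}
\def \cE{{\mathcal E}}
\def \cO{{\mathcal O}}
\def \cP{{\mathcal P}}
\def \cS{{\mathcal S}}
\def \la{\langle}
\def \ra{\rangle}
\def \proof{{\noindent {\bf Proof.} \ \ }}
\renewcommand{\qed}{\begin{flushright} {\bf Q.E.D.}\ \ \ \ \ \end{flushright}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
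\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\baselineskip=16pt

\title[Local rigidity of a Poisson structure]{Local rigidity of a Poisson
structure on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find all smooth Poisson structures near the Foth--Lu structure on an
irreducible compact symmetric space of rank at least three. Up to
diffeomorphism they lie in an explicit finite-dimensional linear family, and
all of them are Poisson homogeneous. We also give a closed formula for the
smooth Poisson cohomology in degrees below the rank.
\end{abstract}

\maketitle

\section{Introduction and the family $\cP$ on $U/K_0$.}

Let $\fg_0=\fk_0+\fp_0$ be a Cartan decomposition of a non-compact real simple
Lie algebra of real rank $r$. Put $\fg=\fg_0\otimes\C$ and $\fu=\fk_0+i\fp_0$,
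and write $\tau$ and $\theta$ for the conjugations fixing $\fg_0$ and $\fu$.
Inside the simply connected group $G$ of $\fg$ we have the analytic subgroups
$G_0$, $K_0$ and $U$. The manifolds $X=U/K_0$ so obtained are the simply
connected irreducible symmetric spaces of compact type, simple groups included,
and $X$ has rank $r$. In this paper we solve the local classification problem
for Poisson structures on $X$ near the structure $\pi_0$ of Foth and Lu
\cite{FL}, when $r\geq 3$.

To recall $\pi_0$, take Iwasawa decompositions $\fg_0=\fk_0+\fa_0+\fn_0$ and
$\fg=\fu+\fa+\fn$ with $\fa_0\subset\fa$ and $\fn_0\subset\fn$. Put
$\ft=i\fa$, $T=\exp\ft$, $l=\dim T$, $\fh=\ft+\fa$ and $\fb=\fh+\fn$. Denote
the Killing form of $\fg$ by $\ll\,,\,\gg$. For the roots $\alpha\in\Delta^+$
occurring in $\fn$, normalize root vectors by $E_{-\alpha}=-\theta E_\alpha$
and $\ll E_\alpha,E_{-\alpha}\gg\,=1$, and put
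\[
X_\alpha=E_\alpha-E_{-\alpha},\qquad Y_\alpha=i(E_\alpha+E_{-\alpha}),\qquad
\Lambda=\frac14\sum_{\alpha\in\Delta^+}X_\alpha\wedge Y_\alpha .
\]
Then $\pi_0$ is the image in $X$ of the multiplicative Poisson structure on $U$
with $r$-matrix $\Lambda$ \cite{LW}; see also \cite{EL}. Every
$R\in\wedge\fu$ defines a multi-vector field $R_X$ through the action of $U$,
and $\pi_0=\Lambda_X$ (Lemma \ref{lem_complex}). Consider the
finite-dimensional vector space
\[
\cP=\{c\,\pi_0+\sigma_X+\beta:\ c\in\R,\ \sigma\in\wedge^2\ft,\
\beta\ \mbox{a $U$-invariant bi-vector field}\}.
\]
Here $\beta=0$ unless $X$ is Hermitian, in which case $\beta$ is a multiple of
the inverse K\"ahler form. Since $\Lambda$ is $T$-invariant and $\beta$ is
invariant and parallel, any two members of $\cP$ have zero Schouten bracket.
So $\cP$ consists of Poisson structures. Each is homogeneous for the
Poisson--Lie structure on $U$ with $r$-matrix $c\Lambda+\sigma$. The parameter
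$\sigma$ is the twist of \cite{LS}, and $\beta$ gives the pencils of \cite{KRR}.
Our main result says that there are no other deformations. We write
$\chi^j(X)$ for the space of smooth $j$-vector fields, with the $C^\infty$
topology.

\begin{thm}\label{thm_main}
Assume that $r\geq3$. Let $p_0=\pi_0$, or more generally
$p_0=c\,\pi_0+\sigma_X$ with $c\neq0$.

1) Every Poisson structure $\pi$ in some neighborhood of $p_0$ in $\chi^2(X)$
has the form
\[
\pi=\varphi^*p,\qquad \varphi\in{\rm Diff}(X),\quad p\in\cP .
\]
The neighborhood can be chosen so that $(\varphi,p)$ lies in a prescribed
neighborhood of $({\rm id},p_0)$ and depends smoothly on $\pi$;

2) the natural map from $\cP$ to the Poisson cohomology $H^2_{p_0}(X)$ is an
isomorphism.
\end{thm}

No symmetry of $\pi$ is assumed, and nothing is assumed about its leaves.
The theorem shows that $\pi$ is nevertheless invariant under an action of $T$,
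is homogeneous under a compact Poisson--Lie group, and is real analytic in
suitable charts.

Foth and Lu computed the $U$-invariant Poisson cohomology of $\pi_0$ and left
the full cohomology for later study. The proof of 2) gives it in all degrees
below the rank. Let $m_1,\dots,m_l$ be the exponents of $\fg$. The
$G$-invariant differential forms on the symmetric space $G/G_0$ are closed and
form an exterior algebra on generators $\omega_k$ of degree $2m_k+1$. They can
be restricted to $X\subset G/G_0$.

\begin{thm}\label{thm_cohomology}
For any $r$ and all $j<r$, the space $H^j_{\pi_0}(X)$ is isomorphic to the
$j$-th cohomology of the differential graded algebra
\[
\wedge\ft\otimes H^\bullet(X)\otimes\R[z_1,\dots,z_l],\qquad
\deg z_k=2m_k,\quad dz_k=[\omega_k|_X],
\]
where $d$ is zero on the first two factors. In particular, suppose that $\fg_0$
has a compact Cartan subalgebra, so that $H^{\rm odd}(X)=0$. Then
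$\dim H^j_{\pi_0}(X)$ is the coefficient of $x^j$ in
$(1+x)^lP_X(x)\prod_k(1-x^{2m_k})^{-1}$, where $P_X$ is the Poincar\'e
polynomial of $X$.
\end{thm}

\begin{rem}{\em
Few degenerate Poisson structures on compact manifolds have a known
neighborhood in the space of all smooth Poisson structures. The closest
results are those of Radko \cite{Radko} for surfaces, of M\u{a}rcu\c{t} and
Osorno Torres \cite{MO} for log-symplectic manifolds, and of M\u{a}rcu\c{t}
\cite{Marcut} for the unit sphere in the dual of a compact semi-simple Lie
algebra. In the first two the structure is symplectic off a smooth
hypersurface. The third, like Conn's theorem \cite{Conn}, rests on the
compactness of a group acting along the leaves. For $\pi_0$ the corresponding
group is the non-compact group $G_0$, and there are leaves of many dimensions.
The case $X=S^2$ is covered by \cite{Radko}, and its Poisson cohomology was
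found by Roytenberg \cite{Roy}. We do not settle the deformation problem for
the other spaces of rank one or two.}
\end{rem}

The Poisson complex is not elliptic. In Section 3 we replace ellipticity by a
weighted estimate, valid in degrees below $r$. It follows the weighted $L^2$
method of H\"ormander \cite{Hor} and Witten \cite{Witten}, but the weight is a
Sobolev weight, a function on $T^*U$, as in microlocal work on hyperbolic flows
\cite{FS}. The point is that this weight is a Kempf--Ness function \cite{KN},
and so is convex along $G_0/K_0$. In Section 4 we prove a vanishing theorem
using the $G_0$-orbits in the flag variety. Section 5 computes the cohomology,
and Section 6 concludes with Hamilton's Nash--Moser theorem.

Throughout the paper we rescale so that $p_0=\pi_0+\sigma_X$. We put
$n=\dim X$ and give $\fg$ the inner product $(x,y)=-\re\ll x,\theta y\gg$.

\section{The Poisson complex and the action of $G_0$ on $U$.}

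For $R\in\wedge^2\fu$ define a skew endomorphism $J_R$ of $\fu$, linear in $R$, by
\[
J_{Z\wedge Z'}\,x=2(x,Z')Z-2(x,Z)Z'.
\]
Then $J_\Lambda X_\alpha=-Y_\alpha$, $J_\Lambda Y_\alpha=X_\alpha$ and
$J_\Lambda\ft=0$. Therefore
\[
\fs=\{ix-J_{\Lambda+\sigma}\,x:\ x\in\fu\}=\fa_\sigma+\fn ,
\]
where $\fa_\sigma$ is a complement of $\ft$ in $\fh$, equal to $\fa$ if
$\sigma=0$. Like $\fu$ and $\fg_0$, the subalgebra $\fs$ is its own annihilator
for ${\rm Im}\ll\,,\,\gg$. If $S=\exp(\fa_\sigma)\exp(\fn)$, multiplication
$S\times U\to G$ is a diffeomorphism. Thus $G$ acts from the right on
$U=S\backslash G$, and this action commutes with left translations by $T$. Let
$\hat Z$ be the vector field on $U$ generated by $Z\in\fg$, and let $V$ be the
$G$-module $C^\infty(U)$.

Take an orthonormal basis $e_1,\dots,e_n$ of $i\fp_0$ and put $P_a=ie_a\in\fp_0$.
We identify $i\fp_0$ with $\fp_0^*$ so that these bases are dual. On
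$\wedge\fp_0^*$ we have exterior multiplication $\epsilon_a$ by $e_a$ and
contraction $\iota_a$ with $P_a$. For a finite-dimensional $G_0$-module $F$,
the $(\fg_0,K_0)$-cochain complex of $V\otimes F$ is
\[
\cC^j(F)=(\wedge^j\fp_0^*\otimes V\otimes F)^{K_0},\qquad
d=\sum_a\epsilon_aL_a ,
\]
where $L_a$ is the action of $P_a$ on $V\otimes F$. Note that
$\cC^j(\R)=\chi^j(X)$. The case $p=p_0$ of 2) below is an instance of Lu's
description of the cohomology of Poisson homogeneous spaces \cite{Lu}, and 1)
can be found in \cite{CP}.

\begin{lem}\label{lem_complex}
1) $\pi_0=\Lambda_X$, and $\pi_0$ vanishes at the base point $o$ of $X$.

2) There are vector fields $L_a(p)$ on $U$, affine in $p\in\cP$, with
$L_a(p_0)=\hat P_a$, such that $d_p=\sum_a\epsilon_aL_a(p)$ equals $[p,\cdot\,]$
up to a fixed non-zero factor. They commute with left translations by $T$, and
transform under $K_0$ as the $P_a$ do.

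3) The brackets $[L_a(p),L_b(p)]$ are tangent to the right $K_0$-orbits.
\end{lem}

\proof The $\fu$-component of $P_a$ in $\fu+\fa+\fn$ is $J_\Lambda e_a$, and it
lies in $\fk_0$. Hence $\Lambda$ has no component in $\wedge^2(i\fp_0)$. So the
left invariant field of $\Lambda$ projects to zero on $X$, which gives 1).

For a $T$-invariant $R\in\wedge^2\fu$, let $L_a^R$ be the vector field
$u\mapsto(J_R\Ad_ue_a)u$. Then $L_a^{\Lambda+\sigma}=\hat P_a$. As an element of
$\cC^1(\R)$, the field $Z_X$ is $u\mapsto\sum_a(Z,\Ad_ue_a)e_a$, and the Lie
derivative along $Z_X$ acts on $\cC^\bullet(\R)$ by the right invariant vector
field of $Z$. So a term $Z\wedge Z'$ of $R$ contributes
\[
2\,Z'_X\wedge[Z_X,\cdot\,]-2\,Z_X\wedge[Z'_X,\cdot\,]
=\pm2\,[Z_X\wedge Z'_X,\cdot\,]
\]
to $\sum_a\epsilon_aL_a^R$. An invariant $\beta$ is parallel for the
Levi-Civita connection, whose covariant derivatives are the fields $\hat e_b$.
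Thus $[\beta,\cdot\,]=\sum_{a,b}\beta_{ab}\,\epsilon_a\hat e_b$ with a constant
$K_0$-invariant matrix $(\beta_{ab})$. This proves 2). Finally $d_p^2=0$ on
$\cC^0(\R)=V^{K_0}$, which is 3).
\qed

Define $\mu:T^*U\to\fg$ by $\xi(\hat Z)={\rm Im}\ll\mu(\xi),Z\gg$. This moment
map satisfies $\mu(\xi g)=\Ad_g^{-1}\mu(\xi)$ for $g\in G$. For $\xi\in T_u^*U$
the element $\zeta=\Ad_u\mu(\xi)$ lies in $\fs$, and $\xi\mapsto\zeta$ is the
right trivialization $T^*_uU\cong\fu^*\cong\fs$. Let $\zeta_\fh$ be the
component of $\zeta$ in $\fa_\sigma$. For $\xi\neq0$ put
\[
|\xi|=|\mu(\xi)|=|\zeta|,\qquad \phi=\log|\xi|,\qquad
\vartheta=|\zeta_\fh|^2/|\zeta|^2\in[0,1].
\]
Let $\tilde L_a$ be the cotangent lift of $L_a(p)$, and put
$\phi_a=\tilde L_a\phi$ and $\phi_{ab}=\tilde L_a\tilde L_b\phi$. These
functions are homogeneous of degree zero. The function $\zeta_\fh$ is the moment
map of the left $T$-action, so it is preserved by $\tilde L_a$. Hence, for every
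$p\in\cP$,
\begin{equation}\label{eq_theta}
\tilde L_a\vartheta=-2\vartheta\,\phi_a .
\end{equation}
Let $\Sigma$ be the compact set of unit covectors that annihilate $\hat Z$ for
all $Z\in\fg_0$.

\begin{lem}\label{lem_convex}
Let $p=p_0$, and let $\xi\in\Sigma$ be a point where all the $\phi_a$ vanish.
Then $\vartheta(\xi)=1$, and the matrix $(\phi_{ab}(\xi))$ is symmetric and
positive semi-definite, of rank at least $r$.
\end{lem}

\proof The element $\mu=\mu(\xi)$ is a unit vector in $\fg_0$. For
$P\in\fp_0$ the operator $\ad P$ is symmetric, and along the flow of $P$ the
function $\phi$ equals $\log|e^{-t\,\ad P}\mu|$. Its derivative at $t=0$ is
$-([P,\mu],\mu)=\,\ll P,[\mu,\theta\mu]\gg$. Since $[\mu,\theta\mu]\in\fp_0$,
the hypothesis says that $[\mu,\theta\mu]=0$. So $\ad\,\zeta$ is a normal
operator. It is triangular in an orthogonal basis of weight vectors, hence
diagonal. Thus $\zeta\in\fa_\sigma$ and $\vartheta=1$. As
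$\fa_\sigma\cap\fu=0$, the component $\mu'$ of $\mu$ in $\fp_0$ is not zero.

The matrix $(\phi_{ab})$ is symmetric because $\phi$ is $K_0$-invariant. Its
quadratic form is the second derivative of $\phi$ along the flow of $P$, namely
$2|[P,\mu]|^2$. The kernel lies in the centralizer of $\mu'$ in $\fp_0$. After
conjugating $\mu'$ into $\fa_0$, the codimension of this centralizer is the
number of positive restricted roots not vanishing on $\mu'$, counted with
multiplicity. The restricted root system is irreducible, so these roots span
$\fa_0^*$, and there are at least $r$ of them.
\qed

\section{Homotopy operators in degrees below the rank.}

In this section either $F=\R$ and $p$ varies near $p_0$ in $\cP$, or $F$ is
arbitrary and $p=p_0$. In both cases we write $d_p=\sum\epsilon_aL_a$. Call a
family of linear operators between spaces of smooth sections {\it tame} if it
is smooth in $p$ and the following holds for the family and for each of its
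$p$-derivatives: for some $m$, it is bounded from the Sobolev space $H^{s+m}$ to
$H^s$ for all large $s$, locally uniformly in $p$. Sums and composites of tame
families are tame.

\begin{prop}\label{prop_homotopy}
Let $j<r$. For $p$ near $p_0$ there are tame families $H_p$, $H'_p$ and $R_p$
such that
\[
1=d_pH_p+H'_pd_p+R_p\qquad\mbox{on }\ \cC^j(F),
\]
and $R_p$ is a composite of two tame families through a fixed
finite-dimensional space. In particular $H^j(\cC(F))$ is finite-dimensional.
\end{prop}

We use the standard calculus of pseudo-differential operators on $U$
\cite{Taylor}. Recall three facts. If $N$ has principal symbol $\nu$, then
$[L_a,N]$ has the same order as $N$ and principal symbol $\tilde L_a\nu$. A
smooth function of a self-adjoint operator of order zero is an operator of order
zero, whose principal symbol is the same function of the original one. If $N$
has order zero and the Hermitian part of its principal symbol is non-negative,
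then $\re\la Nv,v\ra\geq-\varepsilon\|v\|^2-C_\varepsilon\|v\|^2_{-1}$ for every
$\varepsilon>0$ (G{\aa}rding's inequality).

Give $\fu=\fs^*$ the inner product dual to that of $\fs$, and choose an
orthonormal basis containing a basis of $\ft$. Let $\Delta$ be minus the sum of
the squares of the corresponding right invariant vector fields, and let
$\Delta_T$ be the part of this sum coming from $\ft$. The operators $\Delta$
and $\Delta_T$ commute with each other and with right translations. Put
\[
D=(1+\Delta)^{1/2},\qquad \Theta=\Delta_TD^{-2},\qquad \|f\|_s=\|D^sf\|,
\]
where $\|\cdot\|$ is the $L^2$ norm. The principal symbols of $D$ and $\Theta$
are $e^\phi$ and $\vartheta$. Choose smooth real functions $\kappa$ and $g$ on
$\R$ such that
\begin{gather*}
0\leq\kappa\leq1,\qquad \kappa=0\ \mbox{ on }[0,\tfrac12],\qquad\kappa(1)=1,\\
2xg'(x)\leq1\ \mbox{ on }[0,1],\qquad 2xg'(x)=1\ \mbox{ on }[\tfrac12,1].
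\end{gather*}
For real numbers $t>0$ and $s\geq t/2$ put
\[
Q=\kappa(\Theta)+D^{-1/2},\qquad W=D^s\exp\big((s-t/2)\,g(\Theta)\big).
\]
Then $\|Wf\|$ is equivalent to $\|f\|_s$, and
\begin{equation}\label{eq_Q}
\|f\|_{-1/2}\leq\|Qf\|\leq\|f\|+\|f\|_{-1/2}.
\end{equation}
By (\ref{eq_theta}) we have $WL_aW^{-1}=L_a-\Psi_a$, where $\Psi_a$ has order
zero and principal symbol
\begin{equation}\label{eq_psi}
\psi_a=\Big(\frac t2+\big(s-\frac t2\big)
\big(1-2\vartheta g'(\vartheta)\big)\Big)\phi_a .
\end{equation}
The coefficient of $\phi_a$ is at least $t/2$, and equals $t/2$ wherever
$\kappa(\vartheta)\neq0$. This is what will allow a single homotopy operator to
serve for all $s$.

Let $\Phi_a$ be the self-adjoint part of $[L_a,D]D^{-1}$. It is a scalar
operator of order zero with principal symbol $\phi_a$. The operator
\[
h_p=-\sum_b\iota_b\,(L_bQ^2+t\Phi_b)
\]
is $K_0$-invariant, and $\Box_p=d_ph_p+h_pd_p$ is given by
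\begin{equation}\label{eq_box}
\Box_p=-\sum_aL_aQ^2L_a-t\sum_a\Phi_aL_a
-\sum_{a,b}\epsilon_a\iota_b\,[L_a,\,L_bQ^2+t\Phi_b].
\end{equation}

\begin{lem}\label{lem_estimate}
There are a number $t>0$ and a neighborhood of $p_0$ with the following
property. For every $s\geq t/2$ there is a constant $C_s$ such that
\[
\re\la W\Box_pf,Wf\ra\geq\|Wf\|^2-C_s\|Wf\|_{-1}^2
\]
for all $p$ in the neighborhood and all $f\in\cC^j(F)$ with $j<r$.
\end{lem}

\proof Let $p$ range over a bounded set. Put
\[
v=Wf,\qquad x_a=QL_av,\qquad y_a=t\Phi_av,
\]
and write $\|x\|^2=\sum\|x_a\|^2$, $\|y\|^2=\sum\|y_a\|^2$ and $E=\|v\|+\|x\|$.
Call a linear expression in $v$ {\it small} if, for every $\varepsilon>0$, its
norm is at most $\varepsilon E+C_{\varepsilon,s,t}\|v\|_{-1}$. By interpolation
and (\ref{eq_Q}), $Nv$ is small if $N$ has negative order, and $NL_av$ is small
if $N$ has order $-1$. The sign $\gtrsim$ will denote an inequality that holds,
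for every $\varepsilon>0$, up to an error
$\varepsilon E^2+C_{\varepsilon,s,t}\|v\|^2_{-1}$. Constants written $C$ or
$C_\eta$ do not depend on $s$, $t$ or $p$.

We have $L_a^*=-L_a-\delta_a$ for smooth matrix functions $\delta_a$. So for a
self-adjoint scalar operator $N$,
\begin{equation}\label{eq_parts}
-2\,\re\la L_av,Nv\ra=\re\la[L_a,N]v,v\ra+\re\la\delta_aNv,v\ra .
\end{equation}
Put $L'_a=L_a-\Psi_a$ and $M=\sum_a[L_a,\Phi_a]$. We estimate the three sums in
(\ref{eq_box}) in turn, after conjugation by $W$. Note that $W$ commutes with
$Q$.

{\it The first sum.} By (\ref{eq_psi}), both $Q\Psi_a$ and $Q\Psi_a^*$ differ
from $\frac t2Q\Phi_a$ by operators of negative order. Thus, up to small terms,
\begin{equation}\label{eq_two}
QL'_av=x_a-\tfrac12Qy_a,\qquad -Q(L'_a)^*v=x_a+\tfrac12Qy_a+Q\delta_av .
\end{equation}
With (\ref{eq_Q}) this gives
\[
-\sum_a\re\la L'_aQ^2L'_av,v\ra\gtrsim
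\|x\|^2-\tfrac14\|y\|^2-C(\|x\|+\|y\|)\|v\| .
\]

{\it The second sum.} The operator $W\Phi_aW^{-1}-\Phi_a$ has order $-1$, so
it sends $L'_av$ to a small term. By (\ref{eq_psi}) we have
$t\sum\phi_a\psi_a\geq\frac{t^2}2\sum\phi_a^2$. G{\aa}rding's inequality, and
(\ref{eq_parts}) with $N=t\Phi_a$, give
\[
-t\sum_a\re\la W\Phi_aW^{-1}L'_av,v\ra\gtrsim
\tfrac12\|y\|^2+\tfrac t2\,\re\la Mv,v\ra-C\|y\|\|v\| .
\]

{\it The third sum.} The commutator equals
\[
[L_a,L_b]Q^2+L_b[L_a,Q^2]+t[L_a,\Phi_b].
\]
Since $Q^2v$ is $K_0$-invariant, the fields $\hat Z$ with $Z\in\fk_0$ act on it
by constant matrices. By 3) of Lemma \ref{lem_complex}, the first term
therefore contributes $\gtrsim-C\|v\|^2$. Next, $W[L_a,Q^2]W^{-1}$ equals
$2Q[L_a,Q]$ modulo order $-1$. Moving $L'_b$ and $Q$ to the other side of the
inner product and using (\ref{eq_two}), we see that the second term contributes
$\gtrsim-C(\|x\|+\|y\|+\|v\|)\|v\|$. The last term has order zero, and
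conjugation by $W$ does not change its principal symbol.

Put $M'=\sum\epsilon_a\iota_b[L_a,\Phi_b]$. Adding the three estimates, we get
\begin{equation}\label{eq_sum}
\begin{split}
\re\la W\Box_pf,v\ra\gtrsim\ &\|x\|^2+\tfrac14\|y\|^2
+t\,\re\la(\tfrac12M-M')v,v\ra\\
&-C(\|x\|+\|y\|+\|v\|)\|v\| .
\end{split}
\end{equation}
Now apply (\ref{eq_parts}) with $N=tQ\Phi_aQ$. Modulo order $-1$ we have
$[L_a,N]=tQ[L_a,\Phi_a]Q+2t[L_a,Q]Q\Phi_a$, and $t\Phi_aQv-Qy_a$ is small. Hence
\begin{equation}\label{eq_uncertainty}
\|x\|^2+\tfrac14\|y\|^2\geq\|x\|\|y\|\gtrsim
\tfrac t2\,\re\la QMQv,v\ra-C\|y\|\|v\| .
\end{equation}
Let $0<\eta<1$. In (\ref{eq_sum}), apply (\ref{eq_uncertainty}) to the fraction
$1-\eta$ of the first two terms, and use half of what remains to absorb the
cross terms. The result is
\begin{equation}\label{eq_reduced}
\re\la W\Box_pf,v\ra\gtrsim\tfrac\eta2\|x\|^2+\re\la N_0v,v\ra ,
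\end{equation}
where $N_0$ has order zero, does not depend on $s$, and has principal symbol
\begin{gather*}
\nu=\frac{\eta t^2}{8}\sum_a\phi_a^2+t\,\nu_\eta-C_\eta,\\
\nu_\eta=\frac{1+(1-\eta)\kappa(\vartheta)^2}{2}\sum_a\phi_{aa}
-\sum_{a,b}\phi_{ab}\,\epsilon_a\iota_b .
\end{gather*}

It remains to choose the parameters. Let $p=p_0$, and let
$\Sigma'\subset\Sigma$ be the compact set where all the $\phi_a$ vanish. By
Lemma \ref{lem_convex}, $\kappa(\vartheta)=1$ on $\Sigma'$. So for $\eta=0$,
each eigenvalue of $\nu_\eta$ on $\wedge^j\fp_0^*$ at a point of $\Sigma'$ is a
sum of $n-j$ eigenvalues of $(\phi_{ab})$. By the same lemma such a sum is
positive, because $j<r$. Fix $\eta>0$ so small that $\nu_\eta$ is positive
definite on a neighborhood of $\Sigma'$. On the rest of $\Sigma$ the function
$\sum\phi_a^2$ is bounded away from zero. So we can fix $t$ such that
$\nu\geq4$ on $\Sigma$.

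Let $Z_k$ be a basis of $\fk_0$, and let $\xi(L_a)$ denote the value of $\xi$
on the vector field part of $L_a$. By compactness there is a constant $C'$ such
that
\[
\nu+C'\Big(\sum_a\xi(L_a)^2+\sum_k\xi(\hat Z_k)^2\Big)\geq3
\]
for all unit covectors $\xi$. The Hermitian part of the left side stays $\geq2$
for $p$ in a neighborhood of $p_0$, and this neighborhood does not depend on
$s$. The added term is the symbol of the quadratic form
$C'(\sum\|D^{-1}L_av\|^2+\sum\|D^{-1}\hat Z_kv\|^2)$, in which all the
expressions $D^{-1}L_av$ and $D^{-1}\hat Z_kv$ are small. G{\aa}rding's
inequality now gives $\re\la N_0v,v\ra\gtrsim2\|v\|^2$. Insert this in
(\ref{eq_reduced}) and take $\varepsilon$ small.
\qed

\noindent{\bf Proof of Proposition \ref{prop_homotopy}.} \ \
We work in degrees less than $r$. Let $\Pi$ be the spectral projection of $D$
for a bounded interval $[1,\lambda]$. It has finite rank and commutes with $W$.
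For $m>0$ and $\varepsilon\geq0$ put
\[
B_\varepsilon=\Box_p+m\Pi+\varepsilon D^2 .
\]
We have $\|v\|_{-1}^2\leq\|\Pi v\|^2+\lambda^{-2}\|v\|^2$. So if $m$ and
$\lambda$ are fixed large enough, Lemma \ref{lem_estimate} with $s=t/2$ gives
$\|f\|_{t/2}\leq C\|B_\varepsilon f\|_{t/2}$. For $s>t/2$ the lemma gives
$\|f\|_s\leq C_s(\|B_\varepsilon f\|_s+\|f\|_{s-1})$. By interpolation,
\begin{equation}\label{eq_apriori}
\|f\|_s\leq C_s\|B_\varepsilon f\|_s\qquad\mbox{for all }s\geq t/2,
\end{equation}
uniformly in $p$ and $\varepsilon$.

For $\varepsilon>0$ the operator $B_\varepsilon$ has order two and a positive
scalar principal symbol. It is homotopic to $D^2$ through $K_0$-invariant
elliptic operators, so it has index zero on $\cC^j(F)$. By (\ref{eq_apriori})
it is bijective. Letting $\varepsilon\to0$ along a subsequence in the equation
$B_\varepsilon f_\varepsilon=f$, we see that $B_0$ is bijective too. Its inverse
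$\Gamma_p$ is bounded on every $H^s$ with $s\geq t/2$, uniformly in $p$. Since
$\Box_p$ is a polynomial in $p$ with coefficients of order at most two, the
identity $\Gamma_p-\Gamma_{p'}=\Gamma_p(\Box_{p'}-\Box_p)\Gamma_{p'}$ shows that
$\Gamma_p$ is a tame family.

We drop the index $p$. As $\Box$ commutes with $d$, we have
$\Gamma d=d\Gamma-m\Gamma[\Pi,d]\Gamma$ on $\cC^{j-1}(F)$. Therefore, on
$\cC^j(F)$,
\[
1=\Gamma(dh+hd+m\Pi)
=d\,(\Gamma h)+(\Gamma h)\,d+m\Gamma\Pi-m\Gamma[\Pi,d]\Gamma h .
\]
Only the operators $\Gamma$ in degrees $j-1$ and $j$ occur here. Each term
containing $\Pi$ factors through its finite-dimensional range.
\qed

\section{$G_0$-orbits in $Y$ and a vanishing theorem.}

Let $Y=T\backslash U$ be the flag variety of $\fg$. For $y\in Y$ let $\fb_y$ be
the corresponding Borel subalgebra and $\fn_y$ its nilradical. There are
finitely many $G_0$-orbits in $Y$, and the orbit of $\fb$ is the only closed one
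\cite{Wolf}. Let $\fr_y$ be the set of elements of $\fg_0\cap\fb_y$ whose
adjoint eigenvalues are real. By \cite[Lemma 3.2]{FL}, the stabilizer of $y$ in
$G_0$ is the semi-direct product of a compact group $T_y$ and the normal
subgroup $\exp\fr_y$. Moreover $\fr_y$ is the sum of $\fg_0\cap\fn_y$ and the
vector part of a Cartan subalgebra of $\fg_0$. Put
\[
\delta(y)=n-\dim\fr_y .
\]
This is the dimension of the symplectic leaves of $\pi_0$ that correspond to
the orbit of $y$ in \cite{FL}.

\begin{lem}\label{lem_parabolic}
There is a parabolic subalgebra $\fq$ of $\fg_0$, with Langlands decomposition
$\fm'+\fa'+\fn'$, such that $\fb_y\subset\fq_\C$ and $\dim\fa'\geq r-\delta(y)$.
The algebra $\fa'+\fn'$ is an ideal of $\fr_y$.
\end{lem}

\proof Let $w_y$ be the Weyl group element giving the relative position of
$\fb_y$ and $\tau\fb_y$, and let $\ell$ denote length. Then
$\dim(\fg_0\cap\fn_y)=|\Delta^+|-\ell(w_y)$. For the point $\fb$ this relative
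position is the longest element $w_b$ of the subgroup generated by the black
simple roots, those vanishing on $\fa_0$. Since $n=r+\dim\fn_0$, and the vector
part of a Cartan subalgebra has dimension at most $r$,
\[
\delta(y)\geq\dim\fn_0-\dim(\fg_0\cap\fn_y)=\ell(w_y)-\ell(w_b).
\]
The closure of the orbit of $y$ contains $\fb$, so $w_b\leq w_y$ in the Bruhat
order. By the subword property, the set $I$ of simple roots appearing in a
reduced word of $w_y$ contains at most $\delta(y)$ roots that are not black.

The subalgebra generated by $\fb_y$ and $\tau\fb_y$ is the parabolic of type
$I$ containing $\fb_y$. It is $\tau$-stable, so it equals $\fq_\C$ for a
parabolic $\fq$ of $\fg_0$. At most $\delta(y)$ simple restricted roots belong
to $\fm'$, and so $\dim\fa'\geq r-\delta(y)$. Finally $\fa'+\fn'$ lies in the
radical of $\fq_\C$, hence in $\fb_y$, and its elements have real eigenvalues.
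Thus $\fa'+\fn'\subset\fr_y\subset\fq$.
\qed

We now state the facts on Schwartz sections that we need; see \cite{CS}. Let
$\cE$ be a finite-dimensional $G$-homogeneous vector bundle on $Y$. For an open
$G_0$-invariant set $\Omega$, the Schwartz space $\cS(\Omega,\cE)$ consists of
the smooth sections on $Y$ that vanish to infinite order outside $\Omega$.

(S1) (Borel's lemma.) Let $\cO$ be an orbit that is closed in $\Omega$, with
conormal bundle $\mathcal N$. Then
$\cS(\Omega,\cE)/\cS(\Omega\setminus\cO,\cE)$ has a complete decreasing
$G_0$-invariant filtration with graded pieces
$\cS(\cO,\cE\otimes{\rm Sym}^k\mathcal N)$, $k\geq0$.

(S2) (Shapiro's lemma.) Let $\cE'$ be a finite-dimensional $G_0$-homogeneous
bundle on the orbit $\cO$ of $y$, and put $\fg_y=\fg_0\cap\fb_y$. Then
\[
H_k(\fg_0,K_0;\cS(\cO,\cE'))\cong
H_k(\fg_y,T_y;\cE'_y\otimes|\det\fg_y|^{-1}).
\]
Applying Poincar\'e duality on both sides of (S2), we find that
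\begin{equation}\label{eq_shapiro}
H^j(\fg_0,K_0;\cS(\cO,\cE'))\ \mbox{ is a direct summand of }\
H^{j-\delta(y)}(\fr_y,\cE'_y).
\end{equation}

The weight argument in the next proof is modeled on the vanishing theorems
below the real rank in \cite[Chapter V]{BW}.

\begin{thm}\label{thm_vanishing}
If $F$ has no non-zero $G_0$-invariant vector, then $H^j(\cC(F))=0$ for all
$j<r$.
\end{thm}

\proof We complexify, and assume that $F$ is irreducible with highest weight
$\nu\neq0$. By Proposition \ref{prop_homotopy} and the open mapping theorem,
the coboundaries are closed in $\cC^j(F)$. A cocycle is the sum of its Fourier
series for the left $T$-action. So we may replace $V$ by one of its $T$-weight
spaces. This is the space of smooth sections of a homogeneous line bundle $\cE$
on $Y$, induced from a unitary character of the Borel subgroup $ST$.

Exhaust $Y$ by invariant open sets, adding one orbit at a time, and apply (S1).
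Vanishing of cohomology in all degrees below $r$ passes to extensions of
complexes, and to inverse limits of towers of surjections. The conormal space
at $y$ of the orbit of $y$ is $\fg_0\cap\fn_y$. So by (\ref{eq_shapiro}) it is
enough to show that, for all $y$ and $k$,
\[
H^i(\fr_y,\,E\otimes F)=0\ \mbox{ for }i<r-\delta(y),\qquad
E=\cE_y\otimes{\rm Sym}^k(\fg_0\cap\fn_y).
\]
Take $\fq$ as in Lemma \ref{lem_parabolic}. By the Hochschild--Serre spectral
sequence it is enough to show that $H^i(\fa'+\fn',E\otimes F)=0$ for
$i<\dim\fa'$.

Conjugate $\fq$ so that it contains $\fa_0+\fn_0$. Then $\fa'$ has a basis of
fundamental coweights $Z_\gamma$, indexed by the simple restricted roots
$\gamma$ not belonging to $\fm'$. The $(\fa'+\fn')$-module $E$ is filtered by
characters $\nu'$ of $\fa'$. They satisfy $\re\nu'(Z_\gamma)\geq0$, because
$\fg_0\cap\fn_y\subset\fq$ and $\cE_y$ is unitary. By Kostant's theorem
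\cite{Kostant}, every weight of $\fa'$ on $H^i(\fn',F)$ is the restriction of
$w(\nu+\rho)-\rho$ for some $w$ of length $i$, where $\rho$ is half the sum of
the positive roots. A simple reflection moves at most one of the $Z_\gamma$. So
if $i<\dim\fa'$, then $w$ fixes some $Z_\gamma$, and
\[
(w(\nu+\rho)-\rho)(Z_\gamma)=\nu(Z_\gamma).
\]
This number is positive, since $Z_\gamma$ is dominant and has a non-zero
component in each simple factor of $\fg$. Thus zero is not a weight of $\fa'$
on $H^i(\fn',F)\otimes\C_{\nu'}$ for any $i<\dim\fa'$, and the required
vanishing follows.
\qed

\section{Poisson cohomology in degrees below the rank.}

Regard $\fg$ as a real Lie algebra, and let $\cA$ be the differential graded
algebra of $(\fg,K_0)$-cochains with values in $V$. It is the algebra of
$S$-invariant forms on $G/K_0=S\times X$, so
$\cA=\wedge\fs^*\otimes\Omega^\bullet(X)$. Some element of $\fa_\sigma$ acts on
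$\fn$ with eigenvalues of positive real part, and therefore
$H^\bullet(\fs)=\wedge\fa_\sigma^*$. The form ${\rm Im}\ll\,,\,\gg$ identifies
$\fa_\sigma^*$ with $\ft$. Hence
\begin{equation}\label{eq_A}
H^\bullet(\cA)=\wedge\ft\otimes H^\bullet(X).
\end{equation}
The forms $\omega_k$ generate $(\wedge(\fg/\fg_0)^*)^{G_0}$, and we view them
as constant cocycles in $\cA$. Let $\cA[z]=\cA\otimes\R[z_1,\dots,z_l]$, with
$\deg z_k=2m_k$ and $dz_k=\omega_k$. Restriction of cochains to $\fg_0$,
together with $z_k\mapsto0$, is a homomorphism $\cA[z]\to\cC(\R)$.

\begin{prop}\label{prop_model}
The induced map $H^j(\cA[z])\to H^j_{p_0}(X)$ is an isomorphism for $j<r$.
\end{prop}

\proof Filter $\cA$ by the powers of the ideal generated by $(\fg/\fg_0)^*$,
and give $z_k$ the filtration degree $2m_k+1$. The filtration of $\cA[z]$ is
finite in each degree, and our map is the projection to its zeroth graded
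piece. For $i\geq1$ the $i$-th graded piece is the total complex of
$\cC(F_i)$, where $F_i$ is the part of weight $i$ of the Koszul complex
$\wedge(\fg/\fg_0)^*\otimes\R[z_1,\dots,z_l]$.

The complex $F_i$ consists of finite-dimensional $G_0$-modules in degrees
$\geq1$. It is the direct sum of its invariant part and a complex of modules
without invariants. The invariant part is acyclic, since the $\omega_k$ freely
generate an exterior algebra. By Theorem \ref{thm_vanishing}, the other part
contributes no cohomology in total degrees $\leq r$. So the kernel of our map
has no cohomology in degrees $\leq r$.
\qed

\noindent{\bf Proof of Theorem \ref{thm_cohomology}.} \ \
Here $\sigma=0$. The class of $\omega_k$ in (\ref{eq_A}) is found by pulling
$\omega_k$ back to $\exp(\fa)\times X$. This pull-back is invariant under the
normalizer of $T$ in $U$, which acts trivially on $H^\bullet(X)$. The Weyl group
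has no invariants in $\wedge^i\ft$ for $i>0$. So the class is
$1\otimes[\omega_k|_X]$.

Changing $dz_k$ by a coboundary does not change $\cA[z]$ up to isomorphism, so
we may take $dz_k=1\otimes\omega_k|_X$. These elements lie in the subalgebra
$\wedge\ft\otimes\Omega^\bullet(X)^U$, which has zero differential and whose
inclusion in $\cA$ is a quasi-isomorphism. The inclusion remains a
quasi-isomorphism after adjoining the $z_k$. Now apply Proposition
\ref{prop_model}.
\qed

\noindent{\bf Proof of 2) of Theorem \ref{thm_main}.} \ \
Let $\Omega_3$ be the span of the $\omega_k$ of degree three. Proposition
\ref{prop_model} gives an exact sequence
\[
0\longrightarrow H^2(\cA)\longrightarrow H^2_{p_0}(X)\longrightarrow\Omega_3
\longrightarrow H^3(\cA).
\]
If $\fg$ is simple, then $\dim\Omega_3=1$. Otherwise $\fg_0$ is a complex
simple Lie algebra and $\dim\Omega_3=2$. In that case the complex Cartan
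$3$-form of $\fg_0$ does not vanish on $\fp_0$, so some element of $\Omega_3$
restricts to a non-zero invariant form on $X$, which is not exact. In both
cases $H^2(\cA)$ has codimension at most one in $H^2_{p_0}(X)$.

By (\ref{eq_A}), $H^2(\cA)=\wedge^2\ft\oplus H^2(X)$. The cocycle in $\cA^1$
given by $x\in\ft$ has the value $Z\mapsto{\rm Im}\ll x,\Ad_uZ\gg$ at $u\in U$,
and it restricts to $-x_X\in\chi^1(X)$. Every class in $H^2(X)$ is the
Chern--Weil class of an invariant linear form on $\fk_0$. So it is the
restriction to $X$ of a constant cocycle in $\cA^2$, namely the differential of
a $K_0$-invariant extension of that form to $\fg$. Constant cochains restrict to
$U$-invariant elements of $\chi^2(X)$. Thus the image of $H^2(\cA)$ is spanned
by classes of fields $\sigma'_X+\beta$, with $\sigma'\in\wedge^2\ft$ and $\beta$
invariant.

We claim that $p_0$ is not cohomologous to such a field. Suppose that
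\[
p_0+\sigma'_X+\beta=[Z,p_0]
\]
for a vector field $Z$. By averaging we may take $Z$ to be $T$-invariant. Take
divergences with respect to the invariant volume form. The fields $\sigma_X$,
$\sigma'_X$ and $\beta$ have divergence zero, while $\dv\pi_0$ is a non-zero
multiple of $x_X$ for $x=\sum_\alpha[X_\alpha,Y_\alpha]\in\ft$. As $Z$ and
$\dv Z$ are $T$-invariant, we obtain
\[
\dv\pi_0=[Z,\dv\pi_0]\pm[\dv Z,p_0]=\pm[\dv Z,\pi_0].
\]
The right side vanishes at $o$. The left side does not, because $x$ is dual to
a multiple of $\rho$, and $\rho$ does not vanish on $\fa_0$. This proves the
claim.

It follows that $\cP$ maps onto $H^2_{p_0}(X)$, and that this space has
dimension $1+\binom l2+\dim H^2(X)$. The invariant bi-vector fields form a
space of dimension $\dim H^2(X)$, so $\dim\cP$ is at most this number.
\qed

\section{Poisson structures near $\pi_0$.}

Assume that $r\geq3$. For $p\in\cP$ consider the complex
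\[
\chi^1(X)\oplus\cP\stackrel{\partial_p}{\longrightarrow}\chi^2(X)
\stackrel{d_p}{\longrightarrow}\chi^3(X),\qquad \partial_p(Z,q)=d_pZ+q .
\]
We have just shown that it is exact for $p=p_0$.

\begin{lem}\label{lem_split}
For $p$ near $p_0$ there are tame families $H_p$ and $H'_p$ such that
$\partial_pH_p+H'_pd_p=1$ on $\chi^2(X)$.
\end{lem}

\proof Call a family of endomorphisms of $\chi^2(X)$ {\it trivial} if it has
the form $\partial_pH_p+H'_pd_p$ with $H_p$ and $H'_p$ tame. Since
$d_p\partial_p=0$, a product of trivial families is trivial. By Proposition
\ref{prop_homotopy}, $1-R_p$ is trivial, where $R_p=A_pA'_p$ and $A_p$ is
defined on a fixed finite-dimensional space.

Write the image of $A_{p_0}$ as $E_0\oplus E_1$, where $E_0$ is its
intersection with $\ker d_{p_0}$. By exactness we can choose a linear map $B$
with $\partial_{p_0}B=1$ on $E_0$ and $B=0$ on $E_1$. Choose also $B'$ with
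$B'd_{p_0}=1$ on $E_1$. Extend both to continuous operators of finite rank. The
trivial family $N_p=\partial_pB+B'd_p$ then satisfies $(1-N_{p_0})A_{p_0}=0$.
Put $R'_p=(1-N_p)R_p$. The family
\[
1-R'_p=N_p+(1-R_p)-N_p(1-R_p)
\]
is trivial. By the Cayley--Hamilton theorem, $R'_p$ is annihilated by the
polynomial
\[
f_p(x)=x\det\big(x-A'_p(1-N_p)A_p\big).
\]
Its coefficients are smooth in $p$, and $f_{p_0}(1)=1$. Expanding $f_p$ at
$x=1$, we express the identity, for $p$ near $p_0$, as a combination of
positive powers of $1-R'_p$ with smooth coefficients. So the identity is
trivial.
\qed

We recall the Nash--Moser theorem for exact sequences, in the terminology of
\cite{Ham82}.

\begin{thm}[Hamilton {\cite{Ham77}, \cite[III.3.1.1]{Ham82}}]\label{thm_ham}
Let $\mathbf P:\mathcal U\to\mathcal V$ and $\mathbf Q:\mathcal V\to\mathcal W$
be smooth tame maps between open subsets of tame Fr\'echet spaces, with
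$\mathbf Q\circ\mathbf P=0$. Suppose that there are smooth tame families of
linear maps $H(x)$ and $H'(x)$, $x\in\mathcal U$, such that
\[
D\mathbf P(x)\,H(x)+H'(x)\,D\mathbf Q(\mathbf P(x))=1 .
\]
Then for every $x_0\in\mathcal U$ there is a smooth tame map $\mathbf S$ from a
neighborhood of $\mathbf P(x_0)$ to $\mathcal U$ such that
$\mathbf P(\mathbf S(y))=y$ whenever $\mathbf Q(y)=0$.
\end{thm}

\noindent{\bf Proof of 1) of Theorem \ref{thm_main}.} \ \
Let $\mathcal U$ be an arbitrarily small coordinate neighborhood of
$({\rm id},p_0)$ in ${\rm Diff}(X)\times\cP$, and put
\[
\mathbf P(\varphi,p)=\varphi^*p\in\chi^2(X),\qquad
\mathbf Q(\pi)=[\pi,\pi]\in\chi^3(X).
\]
The group ${\rm Diff}(X)$ is a smooth tame Lie group, and its action on tensor
fields is smooth tame \cite[II.2]{Ham82}. So $\mathbf P$ and $\mathbf Q$ are
smooth tame, and $\mathbf Q\circ\mathbf P=0$. Their derivatives are
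\[
D\mathbf P(\varphi,p)(Z\circ\varphi,q)=\varphi^*([Z,p]+q),\qquad
D\mathbf Q(\varphi^*p)(\varphi^*\pi)=2\,\varphi^*[p,\pi].
\]
Up to constant factors, these are $\partial_p$ and $d_p$ transported by
$\varphi$. Transporting the operators of Lemma \ref{lem_split} in the same way,
we obtain the families required in Theorem \ref{thm_ham}. For a Poisson
structure $\pi$ near $p_0$, the pair $(\varphi,p)=\mathbf S(\pi)$ lies in
$\mathcal U$ and satisfies $\varphi^*p=\pi$.
\qed

\begin{exam}{\em
Let $X$ be the Grassmannian of $k$-planes in $\C^m$, with $3\leq k\leq m-3$.
Then $\fg_0={\mathfrak{su}}(k,m-k)$ and $l=m-1$. Every smooth Poisson structure
near $\pi_0$ is diffeomorphic to a member of a linear family with
$\binom{m-1}{2}+2$ parameters: a scale, the parameter of the pencil of
\cite{KRR}, and a twist in $\wedge^2\ft$. If $X$ is a simply connected compact
simple group of rank $r\geq3$, then $l=2r$ and there are $r(2r-1)+1$
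parameters.}
\end{exam}

\begin{thebibliography}{99}

\bibitem{BW} A. Borel and N. Wallach, Continuous cohomology, discrete subgroups,
and representations of reductive groups. Second edition, A.M.S., 2000.

\bibitem{CP} A. Caine and D. Pickrell, Homogeneous Poisson structures on
symmetric spaces. arXiv:0710.4484.

\bibitem{CS} Y. Chen and B. Sun, Schwartz homologies of representations of
almost linear Nash groups. {\it J. Funct. Anal.}, {\bf 280}: 108817, 2021.

\bibitem{Conn} J. Conn, Normal forms for smooth Poisson structures.
{\it Ann. of Math.}, {\bf 121}: 565--593, 1985.

\bibitem{EL} S. Evens and J.-H. Lu, On the variety of Lagrangian subalgebras, I.
{\it Ann. Scient. \'Ec. Norm. Sup.}, {\bf 34}: 631--668, 2001.

\bibitem{FS} F. Faure and J. Sj\"ostrand, Upper bound on the density of Ruelle
resonances for Anosov flows. {\it Comm. Math. Phys.}, {\bf 308}: 325--364, 2011.

\bibitem{FL} P. Foth and J.-H. Lu, A Poisson structure on compact symmetric
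spaces. {\it Comm. Math. Phys.}, {\bf 251}: 557--566, 2004. arXiv:math/0208051.

\bibitem{Ham77} R. Hamilton, Deformation of complex structures on manifolds with
boundary, I. {\it J. Diff. Geom.}, {\bf 12}: 1--45, 1977.

\bibitem{Ham82} R. Hamilton, The inverse function theorem of Nash and Moser.
{\it Bull. Amer. Math. Soc.}, {\bf 7}: 65--222, 1982.

\bibitem{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the
$\bar\partial$ operator. {\it Acta Math.}, {\bf 113}: 89--152, 1965.

\bibitem{KN} G. Kempf and L. Ness, The length of vectors in representation
spaces. {\it Lecture Notes in Math.}, {\bf 732}: 233--243, 1979.

\bibitem{KRR} S. Khoroshkin, A. Radul, and V. Rubtsov, A family of Poisson
structures on Hermitian symmetric spaces. {\it Comm. Math. Phys.}, {\bf 152}:
299--315, 1993.

\bibitem{Kostant} B. Kostant, Lie algebra cohomology and the generalized
Borel--Weil theorem. {\it Ann. of Math.}, {\bf 74}: 329--387, 1961.

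\bibitem{LS} S. Levendorskii and Y. Soibelman, Algebras of functions on compact
quantum groups, Schubert cells and quantum tori. {\it Comm. Math. Phys.},
{\bf 139}: 141--170, 1991.

\bibitem{Lu} J.-H. Lu, Poisson homogeneous spaces and Lie algebroids associated
to Poisson actions. {\it Duke Math. J.}, {\bf 86}: 261--304, 1997.

\bibitem{LW} J.-H. Lu and A. Weinstein, Poisson Lie groups, dressing
transformations, and Bruhat decompositions. {\it J. Diff. Geom.}, {\bf 31}:
501--526, 1990.

\bibitem{Marcut} I. M\u{a}rcu\c{t}, Deformations of the Lie--Poisson sphere of a
compact semisimple Lie algebra. {\it Compositio Math.}, {\bf 150}: 568--578, 2014.

\bibitem{MO} I. M\u{a}rcu\c{t} and B. Osorno Torres, Deformations of
log-symplectic structures. {\it J. London Math. Soc.}, {\bf 90}: 197--212, 2014.

\bibitem{Radko} O. Radko, A classification of topologically stable Poisson
structures on a compact oriented surface. {\it J. Symplectic Geom.}, {\bf 1}:
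523--542, 2002.

\bibitem{Roy} D. Roytenberg, Poisson cohomology of $SU(2)$-covariant
``necklace'' Poisson structures on $S^2$. {\it J. Nonlinear Math. Phys.},
{\bf 9}: 347--356, 2002.

\bibitem{Taylor} M. Taylor, Pseudodifferential operators. Princeton University
Press, 1981.

\bibitem{Witten} E. Witten, Supersymmetry and Morse theory. {\it J. Diff. Geom.},
{\bf 17}: 661--692, 1982.

\bibitem{Wolf} J. A. Wolf, The action of a real semisimple Lie group on a complex
flag manifold, I. {\it Bull. Amer. Math. Soc.}, {\bf 75}: 1121--1237, 1969.

\end{thebibliography}
\end{document}
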